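\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newcommand{\G}{\Gamma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}

\title{Modular forms at the edge of the stable range for automorphism groups of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The rational homology of $\Aut(F_n)$ and $\Out(F_n)$, twisted by the determinant, vanishes in degrees below $n-o(n)$. This slope is optimal: for even $n\ge4$, the homology in degree $n-1$ is at least as large as the space of modular forms of weight $n$.
\end{abstract}
\maketitle

Hatcher and Vogtmann \cite{HV04}, with a correction made jointly with Wahl \cite{HVW06}, proved homology stability for a family of groups $\G_{n,s}$ that begins with $\G_{n,0}=\Out(F_n)$ and $\G_{n,1}=\Aut(F_n)$. Galatius \cite{Gal} then showed that the stable rational homology is trivial. This leaves the question of where stability ends. For $\Aut(F_n)$ the rational stable range extends at least to about $4n/5$ \cite{HV98}, while the virtual cohomological dimension is $2n-2$. The Euler characteristic \cite{BV} shows that there is a great deal of homology in between, but does not say where it begins.

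The action on $H_1(F_n)$ gives each $\G_{n,s}$ a character $\det\colon\G_{n,s}\to\{\pm1\}$, which we regard as a one-dimensional rational representation. Its kernel $S\G_{n,s}$, the special automorphism group, has
$$H_i(S\G_{n,s};\Q)=H_i(\G_{n,s};\Q)\oplus H_i(\G_{n,s};\det).$$
In this note we find the end of the stable range for the second summand, up to an error $o(n)$. Put
$$e(n)=2\sqrt n+6n/\log n .$$
We show that $H_i(\G_{n,s};\det)=0$ for all $s$ when $i<n-e(n)$. In the other direction, for even $n\ge4$ we show that
$$\dim H_{n-1}(\G_{n,s};\det)\ \ge\ \dim M_n ,$$
where $M_n$ is the space of modular forms of weight $n$ for $SL_2(\Z)$. For odd $n\ge3$ we find a class in $H_n(\Aut(F_n);\det)$. The same construction gives finite index subgroups of $\Out(F_n)$ with arbitrarily large Betti numbers in degree $n-2$. Two questions are not settled here: the optimal range for the untwisted summand, and whether the error $e(n)$ can be removed.

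For determinant coefficients, the general theorem of Randal-Williams and Wahl \cite{RW} gives a stable range of slope $1/3$. The groups themselves have been computed in small ranks \cite{BW,GVW}. Modular forms were already known to occur in the homology of $\G_{2,s}$, where they give cycles near the top dimension for $\Out(F_n)$ \cite{CKV,CHKV}. As far as we know, the classes found here are the first infinite family in the rational homology of $S\!\Aut(F_n)$ or $S\!\Out(F_n)$ whose distance from the top dimension grows linearly with $n$.

The vanishing is proved by splitting graphs at the basepoint, as Hatcher and Vogtmann did in \cite{HV98}. The determinant makes every wedge summand of minimal degree anticommute with itself, so that few such summands can occur together. The nonzero classes are detected by Eisenstein series on $GL_n(\Z)$. These series are not new. Their use in cohomology goes back to Harder and Schwermer \cite{Sch}, and classes in degree $n-1$ related to modular forms of weight $n$ appear in \cite{BCG,Bra}. We construct the ones we need and compute their restrictions, because the point is that they survive on $\Aut(F_n)$.

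Throughout, $n\ge2$ and $H=H_1(F_n;\Q)$. We use two standard facts. First, for $s\geq1$ there is a split extension
\begin{equation}\label{ext}
1\to F_n^{s-1}\to\G_{n,s}\to\Aut(F_n)\to1,
\end{equation}
in which $H_q(F_n^{s-1};\Q)$ is a sum of copies of $H^{\otimes q}$ \cite{CHKV}. Second, for every rational representation $V$ of $\Out(F_n)$, Kawazumi's splitting \cite{Kaw} gives
\begin{equation}\label{split}
H_i(\Aut(F_n);V)\cong H_i(\Out(F_n);V)\oplus H_{i-1}(\Out(F_n);V\otimes H).
\end{equation}

We begin with the vanishing. The spine of Auter space is a contractible cube complex on which $\Aut(F_n)$ acts with finite stabilizers. It has a cube for each marked basepointed graph $G$ together with a forest $T\subset G$, and the coordinates of the cube are indexed by the edges of $T$. The \emph{degree} of $G$ is the sum of $|v|-2$ over the vertices $v$ other than the basepoint, where $|v|$ is the valence. The Degree Theorem of \cite{HV98} says that the subcomplex $A_{n,k}$ of graphs of degree at most $k$ is $(k-1)$-connected. This subcomplex has dimension at most $k$. Its $k$-cubes are the pairs $(G,T)$ in which $G$ has exactly $k$ vertices besides the basepoint, all trivalent, and $T$ is a maximal tree.

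\begin{lemma}\label{vanish}
For every $q\ge0$ we have $H_k(\Aut(F_n);\det\otimes H^{\otimes q})=0$ when $k<n-q-e(n)$.
\end{lemma}

\begin{proof}
Write $V=\det\otimes H^{\otimes q}$. Since $A_{n,k}$ is $(k-1)$-connected, $H_k(\Aut(F_n);V)$ is a quotient of the $k$-th homology of the complex $C_*(A_{n,k})\otimes_{\Aut(F_n)}V$. It therefore suffices to show that this complex is zero in degree $k$. In that degree it is the sum, over isomorphism classes of the pairs $(G,T)$ just described, of the coinvariants of
$$\operatorname{or}(T)\otimes\det H_1(G)\otimes H_1(G)^{\otimes q}$$
under $\Aut(G,T)$. Here $\operatorname{or}(T)$ is the sign of the permutation action on the edges of $T$.

Let $G_1,\dots,G_m$ be the closures of the components of the complement of the basepoint, so that $G$ is their wedge. Suppose $G_j$ has rank $r_j$, has $k_j$ trivalent vertices away from the basepoint, and has $h_j$ half-edges at the basepoint. Counting half-edges gives $k_j=2r_j-h_j$. Detaching the $h_j$ half-edges from the basepoint leaves a connected graph of rank $r_j-h_j+1\geq0$. Hence $k_j\ge r_j-1$, with equality exactly when the detached graph is a tree. In that case we call $G_j$ \emph{thin}. Summing over $j$ gives
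\begin{equation}\label{thin}
k\ \ge\ n-\#\{\text{thin summands}\}.
\end{equation}

The space $H_1(G)^{\otimes q}$ is spanned by tensors $v_1\otimes\dots\otimes v_q$ with each $v_i$ in a single $H_1(G_j)$. Such a tensor involves at most $q$ summands. Suppose two thin summands that it does not involve are isomorphic, by an isomorphism respecting the basepoint and $T$. Let $r$ be their rank. Interchanging them is an automorphism of $(G,T)$ that fixes the tensor. It swaps two blocks of $r-1$ edges of $T$, so it acts on $\operatorname{or}(T)$ by $(-1)^{r-1}$. It swaps two $r$-dimensional summands of $H_1(G)$, so it acts on the determinant by $(-1)^r$. The total sign is $-1$, and the generator is zero in the coinvariants.

A nonzero generator therefore has at most $q+N$ thin summands, where $N$ is the largest size of a set of pairwise nonisomorphic thin summands, with forests, of total rank at most $n$. A thin summand of rank $r$ comes from a trivalent tree with $r+1$ leaves and $2r-1$ edges. There are at most $4^r$ such trees, and so at most $16^r$ thin summands with forests. Separating those of rank at most $t$ from the rest gives
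$$N\le 2\cdot16^t+n/(t+1).$$
With $t=\lfloor\log n/\log256\rfloor$ this is at most $e(n)$. By \eqref{thin}, a nonzero generator has $k\ge n-q-e(n)$.
\end{proof}

We turn to the construction of cohomology classes. Let $X$ be the space of positive definite quadratic forms $Q$ on $\R^n$ of determinant one, and write $|v|^2=Q(v)$. The space $X$ is contractible and $GL_n(\Z)$ acts on it properly. So a closed form $\alpha$ on $X$ with $\gamma^*\alpha=\det(\gamma)\,\alpha$ for all $\gamma\in GL_n(\Z)$ defines a class in $H^*(GL_n(\Z);\det\otimes\C)$, and likewise for forms with values in other representations.

Let $U\cong\Z^{n-1}$ be the group of matrices that fix $e_1$ and send $e_j$ to $e_j+m_je_1$ for $j\ge2$. It lifts to the subgroup $\widetilde U\subset\Aut(F_n)$ of automorphisms $x_j\mapsto x_jx_1^{m_j}$. We write $[U]$ for its fundamental class.

\begin{lemma}\label{star}
If $n\ge4$ is even, then $[U]$ is nonzero in $H_{n-1}(GL_n(\Z);\det)$. If $n\ge3$ is odd, then $[U]\otimes e_1$ is nonzero in $H_{n-1}(GL_n(\Z);\det\otimes H)$.
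\end{lemma}

\begin{proof}
For $v\ne0$ let $\ell_v=Q(v,\cdot)/|v|^2$. This is a map from $X$ to the affine hyperplane of covectors that take the value $1$ on $v$. Put
$$\eta_v=\frac{\det(\ell_v,d\ell_v,\dots,d\ell_v)}{(n-1)!}
=\frac{\det(Qv,\,dQ\,v,\dots,dQ\,v)}{(n-1)!\,|v|^{2n}} .$$
This $(n-1)$-form is pulled back from the hyperplane. Hence it is closed, and $d\ell_v\wedge\eta_v=0$. It is homogeneous of degree $-n$ in $v$, and the family $\{\eta_v\}$ is equivariant up to the determinant.

We will integrate over the tori $T_a=(\R/\Z)^{n-1}$, $a>0$, formed by the $U$-orbits of the quadratic forms
$$Q(x)=a^2(x_1+u\cdot x')^2+b^2\|x'\|^2,\qquad u\in\R^{n-1},\quad ab^{n-1}=1 .$$
Here $x=(x_1,x')$ and $\|\cdot\|$ is the Euclidean norm. Each $T_a$ represents $[U]$. Setting $t=v_1+u\cdot v'$ and expanding the determinant, we find
\begin{equation}\label{eta}
\eta_v=\frac{a^{2n-2}\,t^{n-2}\,(a^2t^2-b^2\|v'\|^2)}{(a^2t^2+b^2\|v'\|^2)^n}\;du_2\cdots du_n
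\end{equation}
along these quadratic forms.

Suppose first that $n$ is odd. The series $\sum\eta_v\otimes\ell_v$ over $v\in\Z^n-\{0\}$ converges absolutely, together with its derivatives. Its sum is a closed equivariant form with values in $\det\otimes H^*\otimes\R$. Pairing it with $e_1$ multiplies \eqref{eta} by $a^2t/|v|^2$. The terms with $v'=0$ contribute $2\zeta(n+1)$ to the period over $T_a$. For fixed $v'\neq0$, summing over $v_1$ and integrating over $T_a$ amounts to integrating over $t\in\R$. The substitution $t=b\|v'\|y/a$ then shows that these terms together contribute a constant times $a^{n+1+1/(n-1)}$. The period of a closed form does not depend on $a$, so it equals $2\zeta(n+1)\ne0$.

Now let $n$ be even. For $\operatorname{Re}z>0$ put
$$A(z)=\sum_{v\in\Z^n-\{0\}}|v|^{-z}\eta_v .$$
We use the classical continuation of Epstein zeta functions \cite{Sie}. If $p$ is a homogeneous polynomial of degree $d$, then $\sum p(v)|v|^{-d-n-z}$ continues meromorphically in $z$, smoothly in $Q$. At $z=0$ it has at most a simple pole, with residue the integral of $p$ over the unit sphere of $Q$.

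In an orthonormal basis for $Q$, the polynomial that occurs in $A(z)$ is $\det(v,S_1v,\dots,S_{n-1}v)$, where the $S_i$ are symmetric matrices. Its integral over the sphere is zero. Indeed, replace the sphere by a Gaussian and integrate by parts in the first $v$. Every resulting term contains a factor $\sum_k e_k\wedge S_ie_k=0$. Thus $A(z)$ is holomorphic at $0$, and we put $A=A(0)$. Next,
$$dA(z)=-z\sum|v|^{-z}\,d\log|v|\wedge\eta_v ,$$
so $dA$ is given by an integral over the unit sphere. It is therefore an $SL_n(\R)$-invariant $n$-form. The involution $\iota(Q)=Q^{-1}$ normalizes $SL_n(\R)$ and acts by $-1$ on the tangent space at its fixed point, so it preserves invariant forms of even degree. It follows that $A-\iota^*A$ is closed. It is also equivariant up to the determinant.

It remains to find the period. The substitution used above gives
$$\int_{T_a}A(z)=2\zeta(n+z)\,a^{-z}+C_1(z)\,a^{n+z/(n-1)} .$$
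The terms of $\iota^*A(z)$ are indexed by integral covectors $\phi=(\phi_1,\phi')$. With $w=\phi'-\phi_1u$, the analogue of \eqref{eta} is
$$\pm\frac{b^{2-2n}\,\phi_1^{n-2}\,(a^{-2}\phi_1^2-b^{-2}\|w\|^2)}{(a^{-2}\phi_1^2+b^{-2}\|w\|^2)^n}\;du_2\cdots du_n .$$
Since $n>2$, this vanishes when $\phi_1=0$. For fixed $\phi_1\neq0$, summing over $\phi'$ and integrating over $T_a$ amounts to integrating over $w\in\R^{n-1}$. The substitution $w=b|\phi_1|y/a$ gives
$$\int_{T_a}\iota^*A(z)=C_2(z)\,a^{n+z}.$$
The functions $C_1$ and $C_2$ do not depend on $a$, and they are holomorphic at $0$ because $A(z)$ is. So the period of $A-\iota^*A$ has the form $2\zeta(n)+Ca^n$. It is independent of $a$, so it equals $2\zeta(n)\neq0$.
\end{proof}

Cusp forms enter when the line $\Z e_1$ is replaced by the plane $L=\Z e_1\oplus\Z e_2$. Let $n\ge3$, and let $m=1$ or $m\ge3$. Write $\G(m)\subset SL_2(\Z)$ for the principal congruence subgroup and $S_n(\G(m))$ for its cusp forms of weight $n$. Let $\Delta_m\subset SL_n(\Z)$ consist of the matrices congruent modulo $m$ to a block matrix $\left(\begin{smallmatrix}I_2&*\\0&I_{n-2}\end{smallmatrix}\right)$. Let $N$ be the unipotent group of all such block matrices, so that $N(\Z)=L^{n-2}$, and put
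$$P_m=N(\Z)\rtimes\G(m)\subset\Delta_m .$$
This group has a counterpart in $\Aut(F_n)$. Let $A_m\subset\Aut(F_2)$ be the preimage of $\G(m)$. The automorphisms that act on $F_2=\langle x_1,x_2\rangle$ by an element of $A_m$, and send each $x_j$ with $j\ge3$ into $x_jF_2$, form a group
$$\widetilde P_m\cong F_2^{n-2}\rtimes A_m ,$$
which maps onto $P_m$.

\begin{lemma}\label{cusp}
There is a linear map $f\mapsto c_f$ from $S_n(\G(m))$ to $H^{n-1}(\Delta_m;\C)$ with the following properties.
\begin{enumerate}
\item Its composition with the pullback to $\widetilde P_m$ has a kernel whose dimension is bounded in terms of $n$ alone. The composition is injective if $n$ is even.
\item If $m=1$ and $n$ is even, then $c_f$ lies in $H^{n-1}(GL_n(\Z);\det\otimes\C)$ and vanishes on $[U]$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $Q\in X$ let $a$ be the covolume of $L$. Let $\tau$ be the point of the upper half plane for which $x_1e_1+x_2e_2\mapsto x_1+x_2\tau$ is a similarity from $L_\R$ to $\C$. For $j\ge3$ let $z_j\in\C$ be the image of the orthogonal projection of $e_j$ to $L_\R$. Put
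$$\omega_f=f(\tau)\,d\tau\wedge dz_3\wedge\dots\wedge dz_n .$$
This closed form is invariant under $N(\R)$ and $SL_{n-2}(\R)$. It is invariant under $\G(m)$ because $f$ has weight $n$. Its pointwise norm is a constant times $|f(\tau)|(\operatorname{Im}\tau)^{n/2}a^{-n/2}$.

Let $P^+$ be the stabilizer in $SL_n(\Z)$ of $L$ with its orientation, and form the series
$$E(z)=\sum_{\gamma\in(\Delta_m\cap P^+)\backslash\Delta_m}\gamma^*(a^{-z}\omega_f),\qquad \operatorname{Re}z>n/2 .$$
Its components in an invariant frame are Eisenstein series induced from a discrete automorphic representation of the Levi subgroup, cuspidal on the factor $SL_2$ and trivial on $SL_{n-2}$. Langlands' theorem says that Eisenstein series induced from the discrete spectrum continue meromorphically and have no poles on the unitary axis \cite{Lan}, \cite[Theorem 7.2]{Art}. The modular character of our parabolic subgroup corresponds to $a^{-n}$, and the norm of $\omega_f$ contains its square root. So the unitary axis is $\operatorname{Re}z=0$, and $E=E(0)$ is defined. Moreover, $dE(z)$ is $-z$ times the series of the same kind formed from $d\log a\wedge\omega_f$. Hence $E$ is closed. We let $c_f$ be its class.

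To restrict $c_f$ to $P_m$, we may average $E$ over the compact torus $N(\R)/N(\Z)$. We compute the average of $E(z)$ in the region of convergence. Each term belongs to an oriented sublattice $\Lambda=\gamma^{-1}L$, and we sort the terms by the rank of $\Lambda\cap L$.

If $\Lambda=L$, the terms add up to $a^{-z}\omega$. Here $\omega=\omega_f$ when $m\ge3$. When $m=1$ the opposite orientation also occurs, and $\omega$ is the sum of $\omega_f$ and an antiholomorphic form.

If $\Lambda\cap L=\Z v$, choose an integral functional $\phi$ that vanishes on $L$ but not on $\Lambda$. The maps $x\mapsto x+t\phi(x)v$ form a one-parameter subgroup of $N(\R)$, integral for $t\in\Z$. It preserves $\Lambda_\R$, acts on it by nontrivial unipotent maps, and acts trivially on the quotient. Averaging the term over $t\in\R/\Z$ produces the constant term of $f$ at a cusp, which is zero. The same subgroup works for all the $N(\Z)$-translates of the term, so these terms contribute nothing.

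If $\Lambda\cap L=0$, let $N_\Lambda\subset N(\R)$ be the pointwise stabilizer of $\Lambda$. It fixes the term. The average of the $N(\Z)$-orbit of the term is thus a constant times the integral of its translates over $N(\R)/N_\Lambda$. Every $g\in SL_2(\R)=SL(L_\R)$ agrees on $\Lambda$ with some $g'\in N(\R)$. Then $g$ and $g'$ translate the term in the same way, since they differ by a map of determinant one that is the identity on $\Lambda$. Conjugation by $g$ also preserves the measure on $N(\R)/N_\Lambda$. So this integral is invariant under $N(\R)\rtimes SL_2(\R)$.

By analytic continuation, the average of $E$ is $\omega+\rho_f$, where $\rho_f$ is closed and invariant under $N(\R)\rtimes SL_2(\R)$. Restrict to an orbit $Y$ of this group in $X$. The orbit is contractible, so it computes the cohomology of $P_m$. The invariant forms on $Y$ make up a space whose dimension depends only on $n$. Their cohomology is assembled from the groups
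$$H^p(\mathfrak{sl}_2,SO_2;\textstyle\bigwedge^q\mathfrak n^*)=H^p(S^2)\otimes(\bigwedge^q\mathfrak n^*)^{SL_2},$$
where $\mathfrak n$ is the Lie algebra of $N$. These vanish unless $p$ and $q$ are both even. So $[\rho_f]=0$ in $H^{n-1}(P_m;\C)$ for all $f$ if $n$ is even, and in general for all $f$ in a subspace of codimension bounded in terms of $n$. For such $f$, the restriction of $c_f$ to $P_m$ is $[\omega]$.

To prove (1), we show that $[\omega]$ pulls back nontrivially to $\widetilde P_m$ when $f\neq0$. Write $z_j=\alpha_j+\beta_j\tau$ with $\alpha_j$ and $\beta_j$ real. Then
$$\omega_f=f(\tau)\,d\tau\wedge\bigwedge_{j\ge3}(d\alpha_j+\tau\,d\beta_j).$$
So $[\omega]$ vanishes on $N(\Z)$. In the term $E_2^{1,n-2}$ of the Lyndon--Hochschild--Serre spectral sequence of $P_m$, it gives an Eichler--Shimura class in
$$H^1(\G(m);\operatorname{Sym}^{n-2}L_\C^*)\subset H^1(\G(m);(L_\C^*)^{\otimes(n-2)}).$$
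This class has holomorphic part $f$, so it is nonzero by the Eichler--Shimura isomorphism \cite[Chapter 8]{Shi}. The corresponding term for $\widetilde P_m$ is
$$H^1(A_m;H^{n-2}(F_2^{n-2};\C))=H^1(A_m;(L_\C^*)^{\otimes(n-2)}).$$
Our class maps to it by inflation, which is injective on $H^1$. No differential can land in the column $p=1$, so the pullback of $[\omega]$ is nonzero.

For (2), the reflection $e_3\mapsto-e_3$ normalizes $SL_n(\Z)$ and $P^+$, and it negates $\omega_f$. It therefore negates $E$, so $c_f$ is a class on $GL_n(\Z)$ with determinant coefficients. Finally, $U\subset P_1$, and the period of $\omega$ over $[U]$ is made up of constant terms of cusp forms. These are zero.
\end{proof}

The three lemmas combine to give the following.

\begin{theorem}
\leavevmode
\begin{enumerate}
\item[(a)] For all $s\ge0$, $H_i(\G_{n,s};\det)=0$ when $i<n-e(n)$.
\item[(b)] If $n\ge4$ is even and $s\ge0$, then $\dim H_{n-1}(\G_{n,s};\det)\ge\dim M_n\geq1$.
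\item[(c)] If $n\ge3$ is odd and $s\ge1$, then $H_n(\G_{n,s};\det)\ne0$.
\item[(d)] If $n\ge4$, then $\Out(F_n)$ and $\Aut(F_n)$ have subgroups of finite index with arbitrarily large rational Betti numbers in degree $n-2$.
\end{enumerate}
\end{theorem}

The analogue of (d) for $n=3$ is due to Grunewald and Lubotzky \cite{GL}, and we use one of their representations in the proof. Parts (a) to (c) determine the slope.

\begin{corollary}
Let $d(n,s)$ be the lowest degree in which $H_*(\G_{n,s};\det)$ is nonzero. Then $d(n,s)/n\to1$ as $n\to\infty$, uniformly in $s\ge1$. The same holds for $\Out(F_n)$ as $n\to\infty$ through even values. In particular, no rational stable range for the groups $S\G_{n,s}$ has slope greater than one.
\end{corollary}

\medskip\noindent{\it Proof of the theorem.}
For (a) with $s\geq1$, use the spectral sequence of \eqref{ext}. Its term $E^2_{p,q}$ is a sum of copies of $H_p(\Aut(F_n);\det\otimes H^{\otimes q})$. By Lemma \ref{vanish} this is zero when $p+q<n-e(n)$. The case $s=0$ follows from \eqref{split}.

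For (b), pull back to $\G_{n,s}$ the classes $c_f$ of level one, together with a class on $GL_n(\Z)$ that is nonzero on $[U]$. The latter exists by Lemma \ref{star}. The groups $\widetilde P_1$ and $\widetilde U$ map to $\G_{n,s}$ compatibly with their maps to $GL_n(\Z)$; for $s\ge2$ this uses the splitting of \eqref{ext}. By Lemma \ref{cusp}, the pullbacks of the $c_f$ span a space of dimension $\dim S_n(SL_2(\Z))$, and they vanish on $[\widetilde U]$. The remaining class does not vanish on $[\widetilde U]$. This gives $\dim S_n(SL_2(\Z))+1=\dim M_n$ independent classes.

For (c), Lemma \ref{star} shows that $[\widetilde U]\otimes e_1$ is nonzero in $H_{n-1}(\Out(F_n);\det\otimes H)$. By \eqref{split} this group is a summand of $H_n(\Aut(F_n);\det)$. Since \eqref{ext} splits, that group is in turn a summand of $H_n(\G_{n,s};\det)$.

For (d), let $\chi\colon F_n\to\{\pm1\}$ send $x_n$ to $-1$ and the other generators to $1$. The deck transformation acts on $H_1(\ker\chi;\Z)$, and its $(-1)$-eigenlattice has basis $[x_j]-[x_nx_jx_n^{-1}]$ for $j<n$. The stabilizer of $\chi$ in $\Aut(F_n)$ acts on this lattice, with inner automorphisms acting by $\pm1$. This gives a homomorphism from a finite index subgroup of $\Out(F_n)$ to $GL_{n-1}(\Z)/\{\pm1\}$. On the subgroup $\Aut(F_{n-1})$ that fixes $x_n$, it is induced by the standard representation.

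Now apply Lemma \ref{cusp} in rank $n-1$, with $m\ge3$. The group $\Delta_m$ does not contain $-1$, so it embeds in $GL_{n-1}(\Z)/\{\pm1\}$ with finite index. Let $G_m\subset\Out(F_n)$ be its preimage. The map $\widetilde P_m\to\Delta_m$ factors through $G_m$, and also through the preimage of $G_m$ in $\Aut(F_n)$. Both groups therefore have Betti number in degree $n-2$ at least $\dim S_{n-1}(\G(m))$ minus a constant depending only on $n$. This tends to infinity with $m$. \qed

\end{document}
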